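\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\cd}{{\mathbb{C}^2}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\pp}{\mathbb{P}^1}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\DeclareMathOperator{\supp}{Supp}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{theo}{Theorem}

\title{The critical regularity for Wermer currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how regular the potential of a nonzero closed positive current $T$ in the bidisk can be if $T\wedge T=0$ and the support of $T$ contains no holomorphic disk. Its gradient can have any modulus of continuity $\psi$ with $\psi(r)/r\to\infty$, but it cannot be Lipschitz. More generally, we prove that a current with bounded potential, $T\wedge T=0$ and coefficients in $L\log L$ is laminar. This fails for coefficients in $L^1$. These results answer questions of Dujardin.
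\end{abstract}

\maketitle

\section*{Introduction}

This article deals with closed positive currents $T=dd^cu$ in complex dimension two, where $u$ is a locally bounded plurisubharmonic (psh) solution of $(dd^cu)^2=0$. We want to know exactly how much regularity of $u$ forces $T$ to contain holomorphic disks.

We use the terminology of \cite{bls}. A current is {\em uniformly laminar} if locally it is an integral over a family of disjoint holomorphic graphs. We call $T$ {\em laminar} if in any relatively compact open set, and for any $\e>0$, there is an open subset on which $T$ dominates a uniformly laminar current carrying all but $\e$ of the mass.

\medskip

When $u$ is $C^3$, Bedford and Kalka \cite{bk} showed that $\set{T\neq0}$ is foliated by curves along which $u$ is harmonic. Yang and You \cite{yy} recently extended this to $u\in C^2$, and deduced that $T$ is then laminar. They use the continuity of the Hessian to make $u$ convex in a transverse variable. The class $C^{1,1}$, which arises naturally from the Dirichlet problem \cite{bt}, has remained open. Sibony gave $C^{1,1}$ examples which are not uniformly laminar, and even for these laminarity was not known (see \cite{dg,yy}).

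In the other direction, call {\em gauge} a continuous increasing function $\psi$ on $[0,\infty)$ with $\psi(0)=0$, and write $u\in C^{1+\psi}$ if $\nabla u$ has modulus of continuity $O(\psi)$. Building on \cite{we,ds}, Dujardin \cite{du} constructed solutions $u\in C^{1+\psi}$ for which $\supp T$ contains no holomorphic disk, provided that $\psi(r)/(r\abs{\log r})\to\infty$. He suggested that the logarithm could be removed. He also asked whether $C^{1,1}$ can be reached, and how regular an extremal example can be. Our first result settles these three points.

\begin{theo}\label{thm:main}
For a gauge $\psi$ the following are equivalent:
\begin{enumerate}[i.]
\item there is a nonzero closed positive current $T=dd^cu$ in $\dd^2$ such that $u\in C^{1+\psi}$, $T\wedge T=0$, and $\supp T$ contains no holomorphic disk;
\item $\psi(r)/r\to\infty$ as $r\to0$.
\end{enumerate}
When they hold, $T$ can be chosen with support in $\set{\abs w\leq 1/2}$ and, in addition, either with coefficients in $L^1$, or extremal.
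\end{theo}

An example with $L^1$ coefficients has a support of positive Lebesgue measure. The examples of \cite{du} were expected to have measure zero; for large hulls without disks, but with no current involved, see \cite{dl}.

The implication {\em i.}$\,\Rightarrow\,${\em ii.} comes from the following structure theorem.

\begin{theo}\label{thm:laminar}
Let $u$ be a locally bounded psh function in an open subset of $\cd$, and let $T=dd^cu$. Assume that $T\wedge T=0$, and that $\Delta u$ is a function with $\Delta u\,\log^+\Delta u\in L^1_{\rm loc}$. Then $T$ is laminar. Almost every point, for the trace measure of $T$, lies on a holomorphic disk which is contained in $\supp T$ and along which $u$ is harmonic.
\end{theo}

This covers all $C^{1,1}$ solutions, in particular those of Sibony, and so gives negative answers to the first and third questions of \cite[\S4.4]{du}. Bedford asked whether a dense subset of $\supp T$ is foliated when $u\in C^{1,1}$ (see the introduction of \cite{du}). The theorem gives a positive answer in the measurable sense. It also applies to currents with $L^p$ coefficients for any $p>1$, and by Theorem \ref{thm:main} it is false for $p=1$.

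\medskip

The examples are built in Section \ref{sec:examples}, and the extremal ones in \S\ref{subs:extremal}. We keep from \cite{du} the idea of replacing a tube by many thin ramified tubes, but we obtain these from a truncated elliptic function.

To prove Theorem \ref{thm:laminar} we approximate $T$ by zero sets of random polynomials, as in \cite{sz}. We show that their genus is bounded by a constant times their area, and apply a criterion of de Th\'elin \cite{dt}. Random curves and this criterion were combined for another purpose in \cite{gw}. The genus bound (Section \ref{sec:genus}) rests on estimates for a Bergman kernel (Section \ref{sec:bergman}). The use of Bergman kernels together with an entropy was suggested by the work of Berman and Berndtsson \cite{bb} on the K-energy.

Points of $\cd$ are written $x=(z,w)$, and $dd^c=\frac i\pi\partial\overline\partial$. We write $\Delta=\Delta_z+\Delta_w$ and $\abs{df}^2=\abs{f_z}^2+\abs{f_w}^2$. Integrals of functions are taken against Lebesgue measure unless otherwise specified.

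\section{Examples below $C^{1,1}$}\label{sec:examples}

\subsection{The model}
Let $\nu$ be the normalized area measure of $\dd$, regarded as a $(1,1)$ form on $\pp$. Its logarithmic potential $\Psi$ equals $(\abs\zeta^2-1)/2$ in $\dd$ and $\log\abs\zeta$ outside, so it is $C^{1,1}$. We call {\em simple} a finite convex combination $\nu'=\sum\mu_j\nu_j$ of the normalized area measures of disjoint closed disks $D_j=\overline D(c_j,r_j)$. The potential of such a measure is also $C^{1,1}$.

For $1\leq k\leq\infty$ let
$$\Sigma_k=\set{\sigma\in\zz[i],\ \abs\sigma\leq k},\qquad W_k(\xi)=\sum_{\sigma\in\Sigma_k}\frac1{(\xi-\sigma)^4},\qquad R_k=\frac1{W_k}.$$
Thus $R_\infty$ is an elliptic function of order 4. For finite $k$ put $\kappa=k+\sqrt k$ and $Q_k(\zeta)=R_k(\kappa\zeta)$. Since $\sum_{\abs{\xi-\sigma}\geq t}\abs{\xi-\sigma}^{-4}=O(t^{-2})$ for $t\geq1$, we have:
\begin{enumerate}
\item[(Q1)] $Q_k$ has degree $d_k=4\#\Sigma_k\sim4\pi k^2$, and all its zeros have order 4;
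\item[(Q2)] $\abs{Q_k}\geq k/C$ on $\pp\setminus\dd$;
\item[(Q3)] for each $\lambda<1$, $W_k-W_\infty$ and its derivative tend to 0 uniformly on $D(0,\lambda\kappa)$.
\end{enumerate}

\begin{lem}\label{lem:corrector}
Let $\nu'$ be simple, $A>0$, and $h_k(\zeta,a)=Q_k(\zeta)-a$. For large $k$ there is a function $\Theta_k$ on $\pp\times D(0,A)$ such that
$$dd^c\Theta_k=d_k^{-1}h_k^*\nu'-\nu.$$
On compact subsets, $(\Theta_k)$ is bounded in $C^{1,1}$ and tends to 0 in $C^1$.
\end{lem}

\begin{proof}
The function $\Gamma(p,q,a)=\int\log\abs{p-(a+c)q}\,d\nu'(c)$ is locally $C^{1,1}$ on $(\cd\setminus\set0)\times\cc$. Indeed, for $q\neq 0$ it is the sum of $\log\abs q$ and the potential of $\nu'$ at $p/q-a$, and near $q=0$ it is pluriharmonic. With $P(\zeta)=\prod_{\sigma\in\Sigma_k}(\zeta-\sigma/\kappa)^4$, the function
$$\Phi_k(\zeta,a)=d_k^{-1}\,\Gamma(P,P/Q_k,a)=d_k^{-1}\big(\log\abs{P(\zeta)}+\Gamma(1,W_k(\kappa\zeta),a)\big)$$
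is a potential of $d_k^{-1}h_k^*\nu'$ on $\cc\times\cc$. Put $\Theta_k=\Phi_k-\Psi$. By (Q2), for large $k$ it is pluriharmonic on $\set{1<\abs\zeta\leq\infty}\times D(0,A)$. By the maximum principle and the Cauchy estimates, it is enough to prove the bounds for $\abs\zeta\leq3$.

Let $\theta$ be the convolution of $\log\abs\xi$ with a smooth radial probability density supported in $D(0,1/4)$. Write $\Phi_k(\zeta,a)=\Phi_k^0(\zeta)+d_k^{-1}E_k(\kappa\zeta,a)$, where
\begin{align*}
\Phi_k^0(\zeta)&=\frac1{\#\Sigma_k}\sum_{\sigma\in\Sigma_k}\theta(\kappa\zeta-\sigma)-\log\kappa,\\
E_k(\xi,a)&=\Gamma(1,W_k(\xi),a)+4\sum_{\sigma\in\Sigma_k}\big(\log\abs{\xi-\sigma}-\theta(\xi-\sigma)\big).
\end{align*}
At distance more than $1/4$ from $\Sigma_k$ the last sum vanishes, and $W_k$, $W_k'$, $W_k''$ are uniformly bounded. For $t=\xi-\sigma\in D(0,1/2)$ we have $E_k=\Gamma(t^4,t^4W_k,a)-4\theta(t)$. Here $W_k-t^{-4}$ is uniformly bounded together with its first two derivatives, so $(t^4,t^4W_k)$ stays in a fixed compact subset of $\cd\setminus\set0$. Hence $E_k$ is bounded in $C^{1,1}(\cc\times D(0,A))$. Since $d_k\sim4\pi\kappa^2$, the term $d_k^{-1}E_k(\kappa\zeta,a)$ is bounded in $C^{1,1}$ and tends to 0 in $C^1$.

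By equidistribution, $\Phi^0_k\to\Psi$ in $L^1_{\rm loc}$. It remains to bound $D^2\Phi_k^0$, that is, to bound $\sum_\sigma D^2\theta(\xi-\sigma)$. As $\abs{D^3\theta(\xi)}\leq C(1+\abs\xi)^{-3}$, this sum differs by $O(1)$ from the integral of $D^2\theta(\xi-\cdot)$ over the union of the unit squares centered on $\Sigma_k$. That union differs from $D(0,k)$ by a subset of an annulus of width 2, on which the integral of $(1+\abs{\xi-\cdot})^{-2}$ is $O(1)$. Finally, $\theta*\mathbf 1_{D(0,k)}$ is a mollification of $\pi k^2(\Psi(\xi/k)+\log k)$, whose second derivatives are uniformly bounded.
\end{proof}

\subsection{The inductive step}\label{subs:step}
A {\em tube system} consists of a function $u\in C^{1,1}(\overline\dd{}^2)$ and of finitely many holomorphic maps $f_s:\cd\to\pp$ with weights $m_s>0$. We require that the sets $X_s=\set{\abs{f_s}\leq1}\cap\overline\dd{}^2$ be disjoint and that
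$$dd^cu=\sum_s m_sf_s^*\nu .$$
Then $dd^cu$ is supported in $X=\bigcup X_s$. Moreover $(dd^cu)^2=0$, since up to a pluriharmonic term $u$ is locally a function of a single $f_s$.

Let $t$ be one of the coordinates $z,w$. Given a simple measure $\nu'$ and a polynomial $g(t)$, choose $A>\max_{\overline\dd}\abs g$, let $M=\max_{\supp\nu'}\abs c$, and define
\begin{equation}\label{eq:step}
f_{s,j}=\frac{Q_k(f_s)-g-c_j}{r_j},\qquad m_{s,j}=\frac{m_s\mu_j}{d_k},\qquad u'=u+\sum_sm_s\Theta_k(f_s,g).
\end{equation}
By (Q2), $X_{s,j}\subset X_s$ for large $k$. So \eqref{eq:step} is a new tube system, whose set $X'$ is contained in $X$. By Lemma \ref{lem:corrector},
\begin{equation}\label{eq:bounds}
\norm{u'-u}_{C^{1,1}}=O(1)\quad\text{and}\quad\norm{u'-u}_{C^1}\to0\quad\text{as }k\to\infty.
\end{equation}

\begin{lem}\label{lem:nograph}
Let $B\subset\dd$ be a disk. Suppose that $B$ contains a closed disk $B_0$ such that $\abs g>M$ on $\partial B_0$ and $g$ has exactly one zero in $B_0$, counted with multiplicity. Then $X'$ contains no holomorphic graph over $B$ relative to the coordinate $t$.
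\end{lem}

\begin{proof}
Such a graph would lie in a single $X_s$. The restriction of $f_s$ to it would be a holomorphic function $\zeta(t)$ with $\abs{Q_k\circ\zeta-g}\leq M$. By Rouch\'e's theorem, $Q_k\circ\zeta$ would have a simple zero, which contradicts (Q1).
\end{proof}

\begin{prop}\label{prop:L1}
Given $t$, $B$ and $\eta>0$, one can choose $\nu'$ and $g$ satisfying the hypothesis of Lemma \ref{lem:nograph} and such that $\norm{\Delta u'-\Delta u}_{L^1(\dd^2)}\leq\eta$ for all large $k$.
\end{prop}

\begin{proof}
Fix a small $\e>0$. On the torus $\cc/\zz[i]$ the function $R_\infty$ has degree 4 and is invariant under $\xi\mapsto i\xi$, so its generic fibers are orbits of this rotation. Away from the critical values, the image $\nu_\infty$ of the area measure under $R_\infty$ therefore has a continuous density $\rho_\infty$ satisfying
$$\rho_\infty(R_\infty(\xi))\abs{R_\infty'(\xi)}^2=4 .$$
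By Vitali's covering theorem there are finitely many disjoint closed disks $D_j\subset\cc$, free of critical values, with $\nu_\infty(\bigcup D_j)>1-\e$ and $\min_{D_j}\rho_\infty\geq(1-\e)\max_{D_j}\rho_\infty$. Take $\mu_j$ proportional to $\nu_\infty(D_j)$. The density $\rho'$ of $\nu'$ is then at least $(1-\e)\max_{D_j}\rho_\infty$ on $D_j$. Choose $\tau\in(0,1)$ so small that the periodic set $Y=R_\infty^{-1}\big(\bigcup\overline D(c_j,r_j-2\tau)\big)$ has area more than $1-\e$ in the torus.

Next choose $B_0=\overline D(t_0,\delta)\subset B$, with $\delta$ so small that the strip $Z=\set{\abs{\mathrm{Im}(t-t_0)}<2\delta}$ satisfies $\int_{\dd^2\cap\set{t\in Z}}\Delta u<\e$. Runge's theorem gives a polynomial $g$ with $\abs g<\tau$ on $\overline\dd\setminus Z$ and $\abs{g-(M+2)(t-t_0)/\delta}<1$ on $B_0$. It satisfies the hypothesis of Lemma \ref{lem:nograph}.

Almost everywhere on $\set{\abs{f_s}<1}$ we have, with $\xi=\kappa f_s$,
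$$\Delta u=2m_s\abs{df_s}^2,\qquad \Delta u'=\frac{2\pi m_s}{d_k}\,\rho'(R_k(\xi)-g)\,\abs{\kappa R_k'(\xi)\,df_s-dg}^2 .$$
Fix such a point, with $df_s\neq0$ and $t\notin Z$. Let $k\to\infty$ through values for which $\xi\in Y$. By (Q3), $R_k(\xi)-g$ eventually lies in the same disk $D_j$ as $R_\infty(\xi)$, and $R_k'(\xi)/R_\infty'(\xi)\to1$. Since $2\pi\kappa^2/d_k\to1/2$, we get $\Delta u'\geq(1-\e-o(1))\Delta u$ at this point.

The image of $\mathbf 1_{X_s}\Delta u$ under $f_s$ is absolutely continuous. By the Riemann--Lebesgue lemma, the proportion of this measure carried by $\set{\kappa f_s\notin Y}$ has a limit smaller than $\e$. Dominated convergence now gives
$$\limsup_{k\to\infty}\int_{\dd^2}(\Delta u-\Delta u')^+\leq\e\big(1+2\norm{\Delta u}_{L^1}\big).$$
On the other hand $\int_{\dd^2}(\Delta u'-\Delta u)\to0$, by \eqref{eq:bounds} and the divergence theorem. The result follows by taking $\e$ small.
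\end{proof}

\subsection{Passing to the limit}\label{subs:limit}
Assume that $\psi(r)/r\to\infty$. Enumerate as $(t_n,B_n)_{n\geq1}$ the pairs formed by a coordinate and a disk in $\dd$ with rational center and radius. Start from the tube system $u_0=\Psi(2w)$, $f=2w$, $m=1$. Pass from $(u_{n-1},X_{n-1})$ to $(u_n,X_n)$ by Proposition \ref{prop:L1}, applied to $t_n$, $B_n$ and $\eta=2^{-n}$.

By \eqref{eq:bounds}, $\nabla(u_n-u_{n-1})$ is $C_n$-Lipschitz with $C_n$ {\em independent of $k$}. Choose $\delta_n\in(0,1)$ such that $C_nr\leq2^{-n}\psi(r)$ for $r\leq\delta_n$. Then choose $k$ so large that $2\norm{u_n-u_{n-1}}_{C^1}\leq2^{-n}\psi(\delta_n)$. It follows that $\nabla(u_n-u_{n-1})$ has modulus of continuity $2^{-n}\psi$.

Thus $u_n$ converges in $C^1$ to a psh function $u\in C^{1+\psi}$. By uniform convergence, $T=dd^cu$ satisfies $T\wedge T=0$. Also $\Delta u\in L^1$, and $T\neq0$ because $\norm{\Delta u-\Delta u_0}_{L^1}\leq1<\norm{\Delta u_0}_{L^1}$. The support of $T$ lies in $\bigcap X_n\subset\set{\abs w\leq1/2}$. Any holomorphic disk in $\dd^2$ contains a graph over some $B_n$ relative to $t_n$, so it cannot lie in $\supp T$. This proves the implication {\em ii.}$\,\Rightarrow\,${\em i.} of Theorem \ref{thm:main}, with $L^1$ coefficients.

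\section{Estimates for a Bergman kernel}\label{sec:bergman}

Let $u$ be as in Theorem \ref{thm:laminar}. After a translation and a dilation, $u$ is bounded in the ball $B(0,4)$ and $\Delta u\log^+\Delta u$ is integrable there. For large $A$, the function $\max(u,A\log(\norm x/3))$ equals $u$ in $B(0,2)$ and extends by $A\log(\norm x/3)$ to a psh function on $\cd$. We still denote it by $u$. The hypotheses of the theorem hold in a neighborhood of $\overline\dd{}^2$.

For an integer $N\geq2$, let $H$ be the Hilbert space of entire functions $F$ with
$$\norm F^2=\int_{\cd}\frac{\abs F^2e^{-2Nu}}{(1+\abs z^2)^2(1+\abs w^2)^2}<\infty .$$
It contains the constants, and by the mean value inequality it consists of polynomials of degree at most $AN+4$. Choose an orthonormal basis $(F_j)$ and put
$$K=\sum\abs{F_j}^2,\qquad v=\tfrac12\log K,\qquad S=dd^cv,\qquad\beta=\tfrac12\Delta v,\qquad \phi=v-Nu-\tfrac12\log N .$$
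The function $v$ is smooth. Since $u$ is a locally bounded psh function, $\phi$ is locally bounded and belongs to $W^{1,2}_{\rm loc}$. From now on, constants $C$ may depend on $u$ and on a compact set or a cutoff function, but never on $N$.

\begin{prop}\label{prop:bergman}
For every compact set $L\subset\dd^2$ we have:
\begin{enumerate}[(a)]
\item $\int_L\abs\phi\,\Delta u\leq C$;
\item $\int_L(\phi^2+\abs{\nabla\phi}^2)\leq CN$;
\item $\int_L\beta\,(1+\abs{\log(\beta/N)})\leq CN$;
\item $\int_LS\wedge S\leq CN$.
\end{enumerate}
\end{prop}

The rest of this section is devoted to the proof. Note that $0\leq\Delta_zu,\Delta_wu\leq\Delta u$. Note also that, since $\dim H\leq CN^2$,
\begin{equation}\label{eq:crude}
\int_{\dd^2}(\phi^+)^2\leq\int_{\dd^2}e^{2\phi}\leq\frac{16\dim H}N\leq CN.
\end{equation}

\subsection{The upper bound}
For a strictly psh weight, $Ke^{-2Nu}$ would be of order $N^2$. Here the equation $T\wedge T=0$ brings it down to order $N$.

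\begin{lem}\label{lem:upper}
For every $r<1$, the integral $m(r)=\int_{D(0,r)^2}\phi^+\Delta u$ is bounded independently of $N$.
\end{lem}

\begin{proof}
Fix $r<r'\leq1$ and $t\geq1$, and put $\lambda=e^t$. Let $G_0\leq0$ be a $\zz[i]$-periodic function with $\Delta G_0=2\pi(\sum_{\sigma\in\zz[i]}\delta_\sigma-1)$. Put $G(z)=G_0(\sqrt\lambda z-a)$. By averaging over $a$ in the torus, we can choose $a$ so that $\int_{\dd^2}\abs G\Delta u\leq C$, with $C$ independent of $\lambda$. Let $\Pi(z)$ be the monic polynomial whose roots are the poles of $G$ in $\dd$. Its degree is at most $C\lambda$, and $\log\abs\Pi-G-\frac\pi2\lambda\abs z^2$ is harmonic in $\dd$.

Let $H''\subset H$ be the subspace of functions divisible by $\Pi$, and let $H'$ be its orthogonal complement. The kernel splits accordingly as $K=K'+K''$. Vanishing on a line imposes at most $AN+5$ conditions, so
\begin{equation}\label{eq:Kprime}
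\int_{\dd^2}K'e^{-2Nu}\leq16\dim H'\leq C\lambda N.
\end{equation}
If $H''\neq0$, the function $V=\frac12\log(K''/N)-G$ extends to $\dd^2$ as the sum of $\frac\pi2\lambda\abs z^2$ and a psh function, and $e^V$ is continuous. Thus $O=\set{V>Nu}$ is open, and on it $dd^c\max(V,Nu)\geq\frac\pi2\lambda\,dd^c\abs z^2$. Take a cutoff $\chi\geq0$, equal to 1 on $D(0,r)^2$, supported in $D(0,r')^2$, and with $\norm\chi_{C^2}\leq C(r'-r)^{-2}$. Using $T\wedge T=0$ and then $(V-Nu)^+\leq\phi^++\abs G$, we obtain
\begin{equation}\label{eq:O}
\begin{split}
\lambda\int_{O\cap D(0,r)^2}\Delta_wu&\leq C\int\chi\,dd^c\max(V,Nu)\wedge T\\
&=C\int(V-Nu)^+\,dd^c\chi\wedge T\leq C\,\frac{m(r')+1}{(r'-r)^2}.
\end{split}
\end{equation}
If $H''=0$ we take $O=\emptyset$.

Outside $O$ we have $K''e^{-2Nu}\leq N$, because $G\leq0$. So $\set{\phi>t}\setminus O$ is contained in the set $E\subset\dd^2$ where $K'e^{-2Nu}>(e^{2t}-1)N$. By \eqref{eq:Kprime} the volume of $E$ is at most $Ce^{-t}$. Therefore
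$$\int_E\Delta u\leq\omega(t):=Ce^{-t/2}+\int_{\dd^2\cap\set{\Delta u>e^{t/2}}}\Delta u,$$
and $\int_1^\infty\omega<\infty$ by the $L\log L$ hypothesis. Combine this with \eqref{eq:O}, and add the estimate obtained by exchanging $z$ and $w$. This gives, for some $C_1\geq e$,
$$\int_{\set{\phi>t}\cap D(0,r)^2}\Delta u\leq C_1e^{-t}\,\frac{m(r')+1}{(r'-r)^2}+2\omega(t).$$
Define $t_0\geq1$ by $C_1e^{-t_0}=(r'-r)^2/2$. Integrating over $t\geq t_0$, and using the trivial bound for $t\leq t_0$, we find
$$m(r)\leq\tfrac12m(r')+C\log\frac2{r'-r}.$$
Since $m(1)<\infty$, iterating along $r_j=1-2^{-j}(1-r)$ proves the lemma.
\end{proof}

\subsection{The lower bound and the energy}
We use the Ohsawa--Takegoshi theorem in the following form \cite{oh}. If $\varphi$ is psh on $\cc^n$, $n\leq2$, and $f$ is holomorphic on $\set{x_n=0}$, then $f$ has an entire extension $F$ with
\begin{equation}\label{eq:OT}
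\int_{\cc^n}\frac{\abs F^2e^{-\varphi}}{(1+\abs{x_n}^2)^2}\leq C\int_{\set{x_n=0}}\abs f^2e^{-\varphi}.
\end{equation}
Here $C$ is absolute, and for $n=1$ the last integral is the value at the origin.

For almost every $z_0\in\dd$, the Laplacian of $u(z_0,\cdot)$ in $\dd$ is the function $b=\Delta_wu(z_0,\cdot)$, and $I(z_0)=1+\int_\dd b\log^+b$ is finite. Moreover $I$ is integrable on $\dd$. We fix such a $z_0$ and work on the line $\set{z=z_0}$. The local scale $\rho$ used below is of the kind found in \cite{ch}.

\begin{lem}\label{lem:lower}
There is a Lipschitz function $\phi_0\leq\phi(z_0,\cdot)$ on $\dd$ such that
$$\abs{\phi_0}\leq C\log N,\qquad\abs{\nabla\phi_0}\leq3\sqrt N,\qquad\int_\dd\abs{\phi_0}\,b\leq CI(z_0),$$
with $C$ independent of $z_0$.
\end{lem}

\begin{proof}
Let $\mu$ be the measure with density $\frac N{2\pi}\min(b,1)\mathbf 1_\dd$, so that $\mu\leq dd^c(Nu)$ on the line. Put
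$$\rho(w)=\min\big(1,\ \inf\set{r,\ \mu(D(w,r))\geq2}\big),\qquad q=\sqrt N\rho.$$
The function $\rho$ is 1-Lipschitz, and $1\leq q\leq\sqrt N$. We claim that $\phi_0=-3\log q-C$ is a minorant of $\phi$.

Fix $w_0\in\dd$ and write $\rho$, $q$ for the values at $w_0$. If $\rho<1$ then $\mu(D(w_0,\rho))=2$, and we put
$$U(w)=\int_{D(w_0,\rho)}\log\big(\sqrt N\abs{w-a}\big)\,d\mu(a).$$
The bound on the density of $\mu$ shows that $U$ is continuous and $U\geq-C$. For $\abs{w-w_0}\geq2\rho$ we have $U\geq2\log(\abs{w-w_0}/2\rho)$, because $q\geq1$. Hence $e^{-2U}\leq C(1+\abs{w-w_0}^2/\rho^2)^{-2}$. If $\rho=1$ we put $U=0$.

In both cases $Nu-U$ is subharmonic on the line, and $U(w_0)\leq2\log q$. Apply \eqref{eq:OT} to the weight $2(Nu-U)$ in the variable $(w-w_0)/\rho$. In both cases this gives an entire function $f$ with
$$\abs{f(w_0)}\geq q^{-2}e^{Nu(z_0,w_0)},\qquad\int_\cc\frac{\abs f^2e^{-2Nu}}{(1+\abs w^2)^2}\leq C\rho^2.$$
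A second application of \eqref{eq:OT}, with the weight $2Nu+2\log(1+\abs w^2)$, extends $f$ to some $F\in H$ with $\norm F^2\leq C\rho^2$. As $K\geq\abs F^2/\norm F^2$, we get $e^{2\phi}\geq q^{-6}/C$ at $(z_0,w_0)$. This proves the claim.

The first two estimates on $\phi_0$ are clear. For $s\geq1$, the set $\dd\cap\set{q>s}$ is covered by at most $CN/s^2$ disks of radius $s/\sqrt N$ centered on it. Each of them has $\mu$-mass less than 2. Hence $\int_{\dd\cap\set{q>s}}\min(b,1)\leq Cs^{-2}$, and so $\int_\dd q\min(b,1)\leq C$. The last estimate follows from the elementary inequality $b\log q\leq q\min(b,1)+b\log^+b$.
\end{proof}

Since $\phi^-\leq\abs{\phi_0}$, integration over $z_0$ gives $\int_{\dd^2}\phi^-\Delta_wu\leq C$. The same holds for $\Delta_zu$ by symmetry. Together with Lemma \ref{lem:upper} this proves (a). Lemma \ref{lem:lower} and \eqref{eq:crude} also give $\int_{\dd^2}\phi^2\leq CN$.

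To estimate the gradient, let $\chi\geq0$ be a test function in $\dd^2$. On the line we have $\Delta_w\phi\geq-Nb$, and the function $h=\phi-\phi_0$ satisfies $0\leq h\leq\phi^++\abs{\phi_0}$. Testing the first inequality against $\chi^2h$ yields
$$\int_\dd\chi^2\abs{\nabla_w\phi}^2\leq N\int_\dd\chi^2hb+\int_\dd\chi\abs{\nabla_w\phi}\big(\chi\abs{\nabla\phi_0}+2h\abs{\nabla_w\chi}\big).$$
By the Cauchy--Schwarz inequality and Lemma \ref{lem:lower},
$$\int_\dd\chi^2\abs{\nabla_w\phi}^2\leq CN\Big(I(z_0)+\int_\dd\chi^2\phi^+b\Big)+C\int_\dd(\phi^+)^2.$$
We integrate over $z_0$, using Lemma \ref{lem:upper} and \eqref{eq:crude}. Then we exchange $z$ and $w$. This proves (b).

\subsection{Entropy and self-intersection}
From $\Delta v=N\Delta u+\Delta\phi\geq0$ and (b) we see that $\int_L\beta\leq CN$ for every compact $L\subset\dd^2$. Put $\gamma=\Delta_wv$, $b=\Delta_wu$ and $\ell=\log^+(\gamma/N)$. By Lagrange's identity,
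$$K^2\gamma=2\sum_{j<l}\abs{F_j\partial_wF_l-F_l\partial_wF_j}^2.$$
Hence $\Delta_w\log\gamma\geq-4\gamma$ wherever $\gamma>0$. Let $J=\int\chi^2\ell\gamma$, with $\chi$ as above. Testing the last inequality against $\chi^2\ell$, and using $\ell^2\leq\gamma/N$, we get
$$\int\abs{\nabla_w(\chi\ell)}^2\leq4J+\int\ell^2\abs{\nabla_w\chi}^2\leq4J+C.$$
On the other hand $\gamma=Nb+\Delta_w\phi$, so
$$J=N\int\chi^2\ell b-\int\big(\nabla_w(\chi\ell)+\ell\nabla_w\chi\big)\cdot\chi\nabla_w\phi .$$
Distinguishing the cases $\gamma\geq2Nb$ and $\gamma<2Nb$ shows that $Nb\ell\leq\frac12\gamma\ell+Nb\log^+(2b)$. With (b) this gives
$$\tfrac12J\leq CN+C\sqrt{N(J+1)},$$
so $J\leq CN$. The same holds with $z$ in place of $w$. Since $\beta\leq\max(\Delta_zv,\Delta_wv)$ and $\beta\log^-(\beta/N)\leq N$, we obtain (c).

Finally, $S-NT=dd^c\phi$ and $T\wedge T=0$, so
$$\int\chi\,S\wedge S=\int\phi\,dd^c\chi\wedge(S+NT)=2N\int\phi\,dd^c\chi\wedge T-\int d\phi\wedge d^c\phi\wedge dd^c\chi .$$
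This is $O(N)$ by (a) and (b), which proves (d). \hfill$\square$

\section{Curves of small genus and laminarity}\label{sec:genus}

We keep the notation of Section \ref{sec:bergman}. Our aim is to apply the following result.

\begin{thm}[de Th\'elin \cite{dt}]\label{thm:dt}
Let $(Z_N)$ be a sequence of smooth complex curves in a ball of $\cd$, of area $A_N$ and genus $O(A_N)$. If $[Z_N]/A_N$ converges, then its limit is laminar.
\end{thm}

\begin{prop}\label{prop:curves}
There are smooth curves $Z_N\subset\cd$ such that $[Z_N]/N\to T$ in $\dd^2$ and $Z_N\cap B(0,1/2)$ has genus $O(N)$.
\end{prop}

\begin{proof}
Let $F=\sum a_jF_j$, where the $a_j$ are independent standard complex Gaussian variables, and let $Z=\set{F=0}$. Since $K>0$, Bertini's theorem shows that almost surely $dF\neq0$ on $Z$. At each point $F/\sqrt K$ is a standard Gaussian variable. Hence $\ee\abs{\log\abs F-v}$ and $\ee(\log\abs F-v)$ are absolute constants, and $\ee[Z]=S$.

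\medskip

We first bound the total curvature of $Z$. The form $dz/F_w=-dw/F_z$ is holomorphic and zero-free on $Z$, and the induced metric is $\abs{dF}^2\abs{dz/F_w}^2$. By the Gauss equation, the restriction of $dd^c\log\abs{dF}$ to $Z$ is therefore a positive constant times $\abs{\mathrm{II}}^2d\mathcal H^2$. Here $\mathrm{II}$ is the second fundamental form and $\mathcal H^2$ is the area. For a test function $\chi\geq0$ supported in a compact set $L\subset\dd^2$, Stokes' formula gives
\begin{equation}\label{eq:curv}
\int_Z\chi\,dd^c\log\abs{dF}=\int_Z\chi\,S+\frac12\int_Z\log\frac{\abs{dF}^2}{NK}\,dd^c\chi .
\end{equation}
The first term on the right has expectation $\int\chi\,S\wedge S$, which is $O(N)$ by Proposition \ref{prop:bergman}(d).

For the second term we use the Kac--Rice formula \cite[Chap.~6]{aw}. In our finite dimensional situation it is simply the coarea formula on $\set{(F,x),\ F(x)=0}$. The Jacobian of $F:\cd\to\cc$ is $\abs{dF}^2$, and the density of $F(x)$ at 0 is $1/(\pi K(x))$. Thus
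$$\ee\int_{Z\cap L}\abs{\log\frac{\abs{dF}^2}{NK}}d\mathcal H^2=\frac1\pi\int_L\ee\Big(Y_x\abs{\log(Y_x/N)}\Big),$$
where $Y_x$ is distributed as $\abs{dF(x)}^2/K(x)$ conditioned on $F(x)=0$. It is the squared norm of a centered complex Gaussian vector whose covariance is the complex Hessian of $\log K$. So $\ee Y_x=\beta(x)$ and $\ee Y_x^2\leq2\beta(x)^2$. Applying $y\abs{\log y}\leq1+y^2$ to $y=Y_x/\beta$, we get
$$\ee\big(Y_x\abs{\log(Y_x/N)}\big)\leq\beta\abs{\log(\beta/N)}+3\beta .$$
By Proposition \ref{prop:bergman}(c), the expectation of \eqref{eq:curv} is therefore $O(N)$.

By Markov's inequality we can choose, for each $N$, a function $F$ whose zero set $Z_N$ is smooth and such that
$$\int_{\dd^2}\abs{\log\abs F-v}\leq C,\qquad\int_{Z_N\cap B(0,3/4)}\abs{\mathrm{II}}^2d\mathcal H^2\leq CN .$$
Since $\int_{\dd^2}\phi^2\leq CN$, we have $N^{-1}\log\abs F\to u$ in $L^1(\dd^2)$. Thus $[Z_N]/N\to T$. In particular $Z_N\cap B(0,3/4)$ has area $O(N)$.

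\medskip

It remains to pass from curvature to genus. For $a\in B(0,1/8)$, let $n(a)$ be the number of critical points of $\norm{x-a}^2$ on $Z_N\cap B(a,5/8)$. These are points $x$ at which $a-x$ is normal to $Z_N$. On normal vectors $y$ with $\norm y\leq1$, the map $(x,y)\mapsto x+y$ has Jacobian at most $(1+\abs{\mathrm{II}})^2$. The area formula gives $\int n(a)\,da\leq CN$.

For almost every $a$, the function $\norm{x-a}^2$ is a proper Morse function on $Z_N$. Choose such an $a$ with $n(a)\leq CN$. The first Betti number of $Z_N\cap B(a,5/8)$ is at most $n(a)$, hence so is its genus. This surface contains $Z_N\cap B(0,1/2)$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:laminar}]
The current $T$ does not charge spheres. So if $T\neq0$ in $B(0,1/2)$, the area of $Z_N\cap B(0,1/2)$ is asymptotic to a positive multiple of $N$. By Theorem \ref{thm:dt}, $T$ is laminar in this ball. In the original coordinates, $T$ is thus laminar in every sufficiently small ball. By Vitali's covering theorem it is laminar.

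Let $T'=\int[D_\alpha]\,d\tau(\alpha)$ be a uniformly laminar current with $T'\leq T$ in some open set. Almost every $D_\alpha$ lies in $\supp T$. As $T-T'$ is closed and positive,
$$0\leq\int dd^c(u|_{D_\alpha})\,d\tau(\alpha)=dd^cu\wedge T'\leq T\wedge T=0 .$$
So $u$ is harmonic on almost every $D_\alpha$. Such currents $T'$ exhaust the mass of $T$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of the implication i.$\,\Rightarrow\,$ii. in Theorem \ref{thm:main}]
If {\em ii.} fails, then $\psi(r_j)\leq Cr_j$ for a sequence $r_j\to0$. Let $u\in C^{1+\psi}$. Cutting a segment into pieces of length at most $r_j$ and letting $j\to\infty$ shows that $\nabla u$ is Lipschitz. By Theorem \ref{thm:laminar}, if $T\neq0$ and $T\wedge T=0$, then $\supp T$ contains a holomorphic disk.
\end{proof}

\section{Complements}

\subsection{Extremal examples}\label{subs:extremal}
To finish the proof of Theorem \ref{thm:main}, we run the construction of Section \ref{sec:examples} with a single tube. Two further properties of the $R_k$ are needed.

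First, $\set{\abs{R_k}<1}$ is connected. Indeed, each component contains a point of $\Sigma_k$, and any two points of $\Sigma_k$ are linked by a chain of unit segments with endpoints in $\Sigma_k$. On such a segment, the two terms of $W_k$ corresponding to the endpoints are positive and have sum at least 32. The other terms contribute at most $2\sum_{\sigma\in\zz[i]\setminus0}\abs\sigma^{-4}<20$ in modulus. So $\abs{W_k}>1$ on the segment.

Second, there is $r_0\in(0,1)$ such that no $R_k$ has a critical value in $D(0,5r_0)\setminus\set0$. Indeed $W_k$ is large only near a point $\sigma\in\Sigma_k$, and there $W_k'=-4(\xi-\sigma)^{-5}+O(1)$ uniformly in $k$. We may assume $5r_0<1$. At every step we take for $\nu'$ the normalized area measure of $\overline D(c_0,r_0)$, with $c_0=5r_0/2$, and we take $t=z$.

The tube system then has the form $dd^cu=mf^*\nu$, where $f(z,\cdot)$ is a nonconstant rational function for each $z$. The map $(z,f)$ is proper from $\set{\abs f<1}\cap\dd^2$ to $\dd^2$. We maintain the following conditions, which hold for $f=2w$:
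\begin{enumerate}
\item[(E1)] there is a disk $B'\subset\dd$ such that $f(z,\cdot)$ has no critical value in $\overline\dd$ for $z\in B'$;
\item[(E2)] for each $c\in\dd$, the curve $\set{f=c}$ is irreducible in $\dd^2$.
\end{enumerate}

\begin{lem}
Given a disk $B\subset\dd$ and $\delta>0$, there is a polynomial $g(z)$ such that the following holds for large $k$. The map $f'=(Q_k(f)-g-c_0)/r_0$ satisfies (E1) and (E2), and $X'$ contains neither a graph over $B$ nor a vertical disk of radius $\delta$.
\end{lem}

\begin{proof}
Take $g=\lambda(z-p)(z-q)$, with distinct points $p\in B'$ and $q\in B$. For large $\lambda$, Lemma \ref{lem:nograph} applies near $q$, and $g$ maps a neighborhood of $p$ in $B'$ univalently onto $D(0,2)$. Condition (E1) holds for $f'$ on a small disk about $p$ where $\abs g<r_0$.

By compactness, the image under $f$ of any vertical disk of radius $\delta$ in $X$ contains a disk of fixed radius in $\dd$. Since $R_\infty$ has a pole in each period square, (Q3) shows that for large $k$ this image contains a point where $\abs{Q_k}>A+M$. So the vertical disk is not contained in $X'$.

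We turn to (E2). The curve in question is $Z=\set{Q_k(f)=g+c'}$, with $\abs{c'-c_0}<r_0$. Over $B'$ the set $\set{\abs f<1}$ splits into finitely many sheets, each mapped biholomorphically onto $B'\times\dd$ by $(z,f)$. Let $B''\subset B'$ be the neighborhood of $p$ which $g+c'$ maps univalently onto $\dd$. In each sheet, the part of $Z$ over $B''$ is smooth and isomorphic to $\set{\abs{Q_k}<1}$, hence connected. Every component of $Z$ projects onto $\dd$. So it suffices to join any two of these parts by a path in the regular locus of $Z$.

By (E2) for $f$, the two sheets are joined by a path in $\set{f=0}$ whose endpoints lie over $p$, and along which $f_w\neq0$ and $g'\neq0$. Let $z(s)$ be its projection. Along this path $(z,f)$ are local coordinates. It is therefore enough to find a continuous solution $\zeta(s)$ of $Q_k(\zeta(s))=g(z(s))+c'$ which tends to 0 as $k\to\infty$, uniformly in $s$ and $c'$.

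Lift by $R_k$, starting from $\xi=0$, the segment $[0,c']$ followed by the path $g(z(s))+c'$. There is $\e>0$ such that the components of the preimage under $R_\infty$ of any spherical disk of radius $2\e$ have diameter at most 1. For large $k$, $R_k$ is spherically $\e$-close to $R_\infty$ on $D(0,k/2)$. Cut the path into pieces of spherical diameter less than $\e$, in number independent of $k$ and $c'$. The lift $\xi(s)$ moves by at most 1 on each piece, so it stays bounded. Then $\zeta=\xi/\kappa$ is the required solution.
\end{proof}

We now iterate as in \S\ref{subs:limit}, with $B$ running through the rational disks and $\delta=1/n$. We obtain currents $T_n=dd^cu_n=m_nf_n^*\nu$, with $m_n\to0$. They converge to a current $T=dd^cu$ with $u\in C^{1+\psi}$ and $T\wedge T=0$, whose support contains no holomorphic disk. It is nonzero if $u$ is close enough to $u_0$. Let us check that $T$ is extremal when the successive values of $k$ grow fast enough.

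Let $T'$ be closed, with $0\leq T'\leq T_n$. As $T_n$ has rank at most one, $T'=hT_n$ for a measurable function $0\leq h\leq1$. Closedness means that, where $\abs{f_n}<1$ and $df_n\neq0$, $h$ is locally a function of $f_n$. By (E2), $h=h_0\circ f_n$ almost everywhere on the tube. Put $\overline h=\int h_0\,d\nu$. Then
$$T'-\overline h\,T_n=m_n\,dd^c(U\circ f_n),$$
where $U$ is the logarithmic potential of $(h_0-\overline h)\nu$. It is bounded on $\pp$ by an absolute constant.

Metrize the weak topology by $\sum2^{-j}\abs{\langle\cdot,\alpha_j\rangle}$, where $(\alpha_j)$ is dense among test forms of $C^2$ norm at most 1. We have just seen that $T'$ is within $Cm_n$ of the segment $[0,1]\,T_n$. By weak compactness there is $\e_n>0$ with the following property: if $u$ is psh and $\norm{u-u_n}_\infty\leq\e_n$, then every closed current $T'$ with $0\leq T'\leq dd^cu$ is within $(C+1)m_n$ of this segment. By \eqref{eq:bounds}, the later values of $k$ can be chosen so that the limit $u$ satisfies all these inequalities. Letting $n\to\infty$, we conclude that every closed positive current dominated by $T$ is a multiple of $T$. \hfill$\square$

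\subsection{Remaining questions}
\begin{itemize}
\item[-] Laminarity holds for coefficients in $L\log L$ and fails in $L^1$. We have not located the exact threshold between these two spaces.
\item[-] Let $u$ be a $C^{1,1}$ psh solution of $(dd^cu)^n=0$ in $\cc^n$, with $n\geq3$. Does almost every point, for the trace measure of $(dd^cu)^{n-1}$, lie on a holomorphic disk along which $u$ is harmonic? Lemma \ref{lem:lower} is one-dimensional and would need a substitute.
\end{itemize}

\begin{thebibliography}{BLS}

\bibitem[AW]{aw} J.-M. Aza\"\i s, M. Wschebor, {\em Level sets and extrema of random processes and fields}, Wiley, 2009.

\bibitem[BK]{bk} E. Bedford, M. Kalka, {\em Foliations and complex Monge-Amp\`ere equations}, Comm. Pure Appl. Math. 30 (1977), 543--571.

\bibitem[BLS]{bls} E. Bedford, M. Lyubich, J. Smillie, {\em Polynomial diffeomorphisms of $\cd$. IV}, Invent. Math. 112 (1993), 77--125.

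\bibitem[BT]{bt} E. Bedford, B. A. Taylor, {\em The Dirichlet problem for a complex Monge-Amp\`ere equation}, Invent. Math. 37 (1976), 1--44.

\bibitem[BB]{bb} R. Berman, B. Berndtsson, {\em Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. 30 (2017), 1165--1196.

\bibitem[Ch]{ch} M. Christ, {\em On the $\overline\partial$ equation in weighted $L^2$ norms in $\cc^1$}, J. Geom. Anal. 1 (1991), 193--230.

\bibitem[dT]{dt} H. de Th\'elin, {\em Sur la laminarit\'e de certains courants}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004), 304--311.

\bibitem[Du]{du} R. Dujardin, {\em Wermer examples and currents}, Geom. Funct. Anal. 20 (2010), 398--415; arXiv:0904.4179.

\bibitem[DG]{dg} R. Dujardin, V. Guedj, {\em Geometric properties of maximal psh functions}, in Lecture Notes in Math. 2038, Springer, 2012.

\bibitem[DL]{dl} J. Duval, N. Levenberg, {\em Large polynomial hull with no analytic structure}, in Complex analysis and geometry (Trento, 1995), Longman, 1997.

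\bibitem[DS]{ds} J. Duval, N. Sibony, {\em Polynomial convexity, rational convexity, and currents}, Duke Math. J. 79 (1995), 487--513.

\bibitem[GW]{gw} D. Gayet, J.-Y. Welschinger, {\em Exponential rarefaction of real curves with many components}, Publ. Math. IH\'ES 113 (2011), 69--96.

\bibitem[Oh]{oh} T. Ohsawa, {\em On the extension of $L^2$ holomorphic functions II}, Publ. Res. Inst. Math. Sci. 24 (1988), 265--275.

\bibitem[SZ]{sz} B. Shiffman, S. Zelditch, {\em Distribution of zeros of random and quantum chaotic sections of positive line bundles}, Comm. Math. Phys. 200 (1999), 661--683.

\bibitem[We]{we} J. Wermer, {\em Polynomially convex hulls and analyticity}, Ark. Mat. 20 (1982), 129--135.

\bibitem[YY]{yy} Y. Yang, Z. You, {\em Foliations and laminar currents for $C^2$ maximal plurisubharmonic functions}, arXiv:2610.28262 (2026).

\end{thebibliography}

\end{document}
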